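\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On the growth of a single Hecke eigenvalue in a Hida family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that one Hecke operator away from $p$ detects complex multiplication in a $p$-adic family of ordinary cusp forms. In a family without CM, the degree of the eigenvalue of $T_\ell$ over $\Q(\mu_{p^\infty})$ tends to infinity in every fixed weight, provided that some member of weight at least three is ordinary at a prime above $\ell$. This condition can be checked for a given $\ell$ and holds for a set of primes of density one. The proof uses the Manin--Mumford theorem for formal tori to produce an algebraic equation for the eigenvalue, and then transfers that equation to an $\ell$-adic family.
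\end{abstract}

\maketitle

\section{Introduction}
The Hecke eigenvalues of a cusp form with complex multiplication are sums of values of a Hecke character. In a $p$-adic family of such forms they therefore have bounded degree over the cyclotomic field $\Q_\infty:=\Q(\mu_{p^\infty})$. The study of the converse was begun by H. Hida \cite{Hid11,Hid14}: one fixes the weight, lets the character at $p$ become more and more ramified, and asks whether bounded degree forces complex multiplication.

Hida gives two criteria of this kind. One concerns $U_p$. It is special because the whole Hecke field of an ordinary form has bounded degree over the field generated by $\Q_\infty$ and that eigenvalue. The other \cite[Theorem 3.1]{Hid14} concerns the operators $T_\ell$, and has been applied by E. Stubley \cite{Stu21} to forms of weight one. It requires a bound for all $\ell$ in a set of positive density, so it gives no information about any particular prime $\ell\neq p$. In this article we treat an individual prime.

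Let $p\geq5$ be a prime and let $N$ be prime to $p$. By a \emph{member} of a Hida family we mean a classical specialization of weight at least $2$.

\begin{theorem}\label{thm:main}
Let $\I$ be a $p$-adic cuspidal Hida family of tame level $N$ without CM, and let $\ell\geq5$ be a prime not dividing $Np$. Suppose that for some member $g$ of weight at least $3$, the eigenvalue $a_\ell(g)$ is a unit at some prime above $\ell$. Then for all $k\geq2$ and $D\geq1$, only finitely many members $f$ of weight $k$ satisfy
\[
[\Q_\infty(a_\ell(f)):\Q_\infty]\leq D .
\]
For each such family, the hypothesis on $\ell$ holds for a set of primes of density one.
\end{theorem}

For instance, Ramanujan's $\Delta$ is ordinary at $11$ and at $13$, so the theorem applies to $T_{13}$ on the $11$-adic family through $\Delta$. We expect that the hypothesis on $\ell$ is unnecessary, but we have not been able to remove it; see Question \ref{question}.

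The proof has three steps. In Section \ref{sec:MM} we show that an eigenvalue of bounded degree is an algebraic function on a torus, and that raising the weight translates by an \emph{algebraic} point of this torus. The combination of J. Loxton's theorem \cite{Lox72} with a Manin--Mumford statement goes back to R. Dvornicich and U. Zannier \cite{DZ07}, and Stubley \cite{Stu21} used Loxton's theorem for power series with cyclotomic values. In Section \ref{sec:p} we deduce the criterion for $U_p$:

\begin{theorem}\label{thm:Up}
Let $\I$ be a $p$-adic cuspidal Hida family. If $a_p(f)$ has bounded degree over $\Q_\infty$ for infinitely many members $f$ of one weight, then $\I$ has CM.
\end{theorem}

This statement is Hida's. We include a different proof because the earlier arguments, as we read them, use a finiteness property of Weil numbers which fails; see Remark \ref{rem:weil}. The last step, in Section \ref{sec:l}, changes the prime. The equation on the torus produces infinitely many $\ell$-ordinary forms of fixed level, and its $\ell$-adic limit is an equation for $U_\ell$ on an $\ell$-adic family. Theorem \ref{thm:Up} is then applied to that family.

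Finally, the result has a functional form. Write $\Lambda=\Z_p[[t-1]]$ for the weight algebra, and $a_\ell\in\I$ for the image of $T_\ell$.

\begin{corollary}\label{cor:trans}
Under the hypotheses of Theorem \ref{thm:main}, the element $a_\ell$ is transcendental over the field $\Q_p(t^h:h\in\Z_p)$.
\end{corollary}

\section{Manin--Mumford and eigenvalues of bounded degree}\label{sec:MM}
Fix $\Qb\subset\Qb_p$ and put $u=1+p$. For a number field $E$ write $E_\infty=E(\mu_{p^\infty})$. The \emph{house} of an algebraic number is the largest absolute value of its complex conjugates.

We recall what we need from \cite{Hid86a,Hid86b}. The ordinary cuspidal Hecke algebra $\hh$ of tame level $N$ is free of finite rank $R$ over $\Lambda$. Let $k\geq2$ and let $\zeta$ be a root of unity of order $p^{r-1}$. The homomorphisms $P:\hh\to\Qb_p$ extending $t\mapsto u^k\zeta$ are exactly the eigensystems of the normalized $p$-ordinary eigenforms $f_P\in S_k(\Gamma_1(Np^r))$ whose character has $p$-component sending $u$ to $\zeta$. We call them \emph{points of weight $k$}. A Hida family is the quotient $\I$ of $\hh$ by a minimal prime. It is a domain, finite and torsion-free over $\Lambda$. For a prime $q\nmid N$ let $a_q\in\I$ be the image of $T_q$, or of $U_p$ if $q=p$. By Deligne's bound, $P(a_q)$ is an algebraic integer of house at most $2q^{(k-1)/2}$.

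The family has CM if there is an imaginary quadratic field such that $a_q=0$ for all inert $q\nmid Np$. In that case all its members have CM. Otherwise only finitely many members have CM, because there are finitely many quadratic fields unramified outside $Np$ and a nonzero element of $\I$ vanishes at finitely many points.

We begin with three general facts about roots of unity.

\begin{lemma}\label{lem:indep}
If a finite sum $\sum_{h\in\Z_p}c_h\zeta^h$ with $c_h\in\Qb_p$ vanishes for infinitely many $\zeta\in\mu_{p^\infty}$, then all $c_h$ are zero.
\end{lemma}
\begin{proof}
By Weierstrass preparation $\sum c_ht^h=0$, so the sum vanishes for every $\zeta$. Choose $m$ such that the exponents are distinct modulo $p^m$, and apply Fourier inversion on $\mu_{p^m}$.
\end{proof}

The next statement is an easy case of Loxton's theorem.

\begin{lemma}\label{lem:loxton}
Given a number field $E$ and $C>0$, there are an integer $m$ and a finite set $\mathcal E\subset\Qb$ such that every algebraic integer in $E_\infty$ of house at most $C$ has the form $\sum_{j=1}^m e_j\omega_j$ with $e_j\in\mathcal E$ and $\omega_j\in\mu_{p^\infty}$.
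\end{lemma}
\begin{proof}
Choose a basis $(y_i)$ of $E_\infty/\Q_\infty$ consisting of algebraic integers, with dual basis $(y_i^*)$. The formula $x=\sum\operatorname{Tr}(xy_i)y_i^*$ reduces us to $E=\Q$. Let $x\in\Z[\zeta]$ with $\zeta$ of order $p^n$, and write $x=\sum_{0\leq j<p^{n-1}}x_j\zeta^j$ with $x_j\in\Z[\mu_p]$. The mean of $|x|^2$ over all complex embeddings is the sum of the means of the $|x_j|^2$. Each nonzero $x_j$ contributes at least $1$, since its norm is a nonzero integer. Hence at most $C^2$ of the $x_j$ are nonzero, and they lie in a finite set.
\end{proof}

By a \emph{torsion coset} in a formal torus we mean the image of a map
\[
(s_1,\dots,s_n)\longmapsto\Big(\xi_j\prod_i s_i^{e_{ij}}\Big)_j,\qquad n\geq0,\quad \xi_j\in\mu_{p^\infty},\quad e_{ij}\in\Z_p .
\]
The following form of Manin--Mumford is due to P. Monsky \cite{Mon81}; see also V. Serban \cite{Serb18}.

\begin{theorem}\label{thm:MM}
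Let $G\in\cO[[y_0-1,\dots,y_m-1]]$, where $\cO$ is the ring of integers of a finite extension of $\Q_p$. The zeros of $G$ in $\mu_{p^\infty}^{m+1}$ lie on finitely many torsion cosets, on each of which $G$ vanishes identically.
\end{theorem}

We say that $a_q$ has \emph{bounded degree} if $[\Q_\infty(P(a_q)):\Q_\infty]$ is bounded on an infinite set of points of one weight. For the rest of this section, fix $q\nmid N$ and assume that $a:=a_q$ has bounded degree. Let $d$ be the least integer for which there are a number field $E$, a weight $k_0\geq2$, and infinitely many points $P$ of weight $k_0$ with $[E_\infty(P(a)):E_\infty]=d$. By minimality, for every number field $E'$ and every $k\geq2$,
\begin{equation}\label{eq:min}
[E'_\infty(P(a)):E'_\infty]\geq d\quad\text{for all but finitely many $P$ of weight $k$.}
\end{equation}

\begin{lemma}\label{lem:equation}
There exist $v\geq0$, a finite Galois extension $L/\Q_p$ containing $\mu_{p^v}$, a domain $\J$ finite over its subring $\cO_L[[s-1]]$, and an embedding $\I\subset\J$ extending $t\mapsto u^{k_0}s^{p^v}$, such that $a$ is a root of a polynomial
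\[
\Phi(X,s)=X^d+\sum_{i=1}^d\sum_{h\in\Z_p}c_{i,h}\,s^hX^{d-i}
\]
with finitely many nonzero coefficients $c_{i,h}\in\Qb\cap L$.
\end{lemma}
\begin{proof}
Consider the points $P$ in the definition of $d$, and write $P(t)=u^{k_0}\zeta_P$. The coefficients of the minimal polynomial of $P(a)$ over $E_\infty$ are algebraic integers of bounded house. By Lemma \ref{lem:loxton}, after passing to an infinite subset, this minimal polynomial is $F(X,\omega_P)$. Here $\omega_P\in\mu_{p^\infty}^m$, and $F\in\Qb[X,y_1,\dots,y_m]$ is monic of degree $d$ in $X$ and independent of $P$.

Let $Q(X,t)\in\Lambda[X]$ be the minimal polynomial of $a$ over $\Frac\Lambda$. The power series
\[
G(y_0,\dots,y_m)=\Res_X\big(Q(X,u^{k_0}y_0),F(X,y_1,\dots,y_m)\big)
\]
has bounded coefficients in a finite extension of $\Q_p$. It vanishes at the points $(\zeta_P,\omega_P)$, and $\zeta_P$ takes infinitely many values. By Theorem \ref{thm:MM}, it vanishes on a torsion coset on which $y_0$ is not constant. We keep one parameter on which $y_0$ depends and set the others equal to $1$. After a substitution $s\mapsto\xi s^e$ with $\xi\in\mu_{p^\infty}$ and $e\in\Z_p^\times$, we obtain
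\[
G(s^{p^v},\xi_1s^{e_1},\dots,\xi_ms^{e_m})=0 .
\]
Put $\Phi=F(X,\xi_1s^{e_1},\dots,\xi_ms^{e_m})$ and choose $L$ large enough. Then $\Phi$ and $Q$ have a common root in an algebraic closure $\Omega$ of $\Frac\cO_L[[s-1]]$. Since $Q$ is irreducible, some $\Lambda$-embedding $\I\to\Omega$ sends $a$ to this root. Let $\J$ be the ring generated by its image and $\cO_L[[s-1]]$.
\end{proof}

Fix $w\in\Qb$ with $w^{p^v}=u$, and put
\[
\beta_h=w^h\in\Qb_p,\qquad \gamma_{i,h}(k)=c_{i,h}\beta_h^{k-k_0},\qquad c_i(k,\zeta)=\sum_h\gamma_{i,h}(k)\zeta^h .
\]
Taking logarithms shows that $\beta_h$ is a root of unity only for $h=0$. For $k\geq2$ and $\zeta\in\mu_{p^\infty}$, evaluation at $s=w^{k-k_0}\zeta$ extends to $\J$. The restriction to $\I$ of any extension is a point $P$ of weight $k$, which we say lies \emph{above} $(k,\zeta)$. Then $P(a)$ is a root of
\[
\Phi_{k,\zeta}(X):=X^d+\sum_{i=1}^dc_i(k,\zeta)X^{d-i}.
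\]
Each point lies above finitely many pairs. Conversely, every point of $\I$ of weight $k$ extends to $\J$. After composition with an element of $\Gal(\Qb_p/\Q_p)$ the extension is $\cO_L$-linear, so this conjugate point lies above some $(k,\zeta)$.

Let $H\subset\Z_p$ be the group generated by the exponents $h$ occurring in $\Phi$. It is free abelian of finite rank. Let $\T$ be the torus over $\Qb$ with character group $H$, and regard $\Phi$ as a polynomial $\Phi(X,z)\in\Qb[H][X]$. Its zero locus $Y\subset\mathbb A^1\times\T$ is finite over $\T$. Write $z_\zeta$ for the point $h\mapsto\zeta^h$ of $\T$, and $b\in\T(\Qb_p)$ for the point $h\mapsto\beta_h$. Thus $\Phi_{k,\zeta}(X)=\Phi(X,b^{k-k_0}z_\zeta)$. The points $z_\zeta$ are Zariski dense by Lemma \ref{lem:indep}.

\begin{lemma}\label{lem:PB}
For every $m\geq1$, the polynomial $\Phi(X,z^m)$ is irreducible in $\Qb[H][X]$.
\end{lemma}
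\begin{proof}
Otherwise it is a product of monic factors of degree less than $d$, defined over a number field $E'\supset\mu_m$. Every $z_\zeta$ is the $m$-th power of a point of $\T(E'_\infty)$. Hence $\Phi_{k_0,\zeta}$ is reducible over $E'_\infty$ for all $\zeta$, contrary to \eqref{eq:min}.
\end{proof}

So far we have used only the weight $k_0$. A second weight enters through the stabilizer of $Y$.

\begin{lemma}\label{lem:stab}
The point $b$ is algebraic.
\end{lemma}
\begin{proof}
Let $W\subset\T$ be the Zariski closure of $b$ over $\Qb$. Choose $b_0\in W(\Qb)$ and put $W_1=b_0^{-1}W$. For each $\zeta$, choose $P$ above $(k_0+1,\zeta)$. Then $(P(a),bz_\zeta)\in Y$. As $P(a)$ and $z_\zeta$ are algebraic, it follows that $\{P(a)\}\times Wz_\zeta\subset Y$. The closed set
\[
Y'=\{(x,z)\in Y:\{x\}\times zW_1\subset Y\}
\]
therefore has a point over every $b_0z_\zeta$, and so dominates $\T$. Since $Y$ is irreducible and finite over $\T$, we get $Y'=Y$. Thus every $y\in W_1$ stabilizes $Y$. Since $\Phi$ is monic and irreducible, this means that $\Phi(X,zy)=\Phi(X,z)$. All exponents occurring in $\Phi$ are then trivial on $y$, so $y=1$. Hence $W$ is a point.
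\end{proof}

Enlarge $E$ so that it contains the $c_{i,h}$, the $\beta_h$ for $h\in H$, and the values of all Dirichlet characters modulo $Np$. Then $\Phi_{k,\zeta}\in E_\infty[X]$ in every weight. By \eqref{eq:min}, for each $k\geq2$ and all but finitely many $\zeta$,
\begin{equation}\label{eq:minpoly}
\Phi_{k,\zeta}\text{ is the minimal polynomial over $E_\infty$ of $P(a)$, for $P$ above }(k,\zeta).
\end{equation}
Recall that a \emph{Weil $q$-number of weight $i$} is an algebraic integer all of whose complex conjugates have absolute value $q^{i/2}$. Such a number divides $q^i$.

\begin{lemma}\label{lem:weil}
Suppose that $c_{i,h}\neq0$.
\begin{enumerate}
\item The numbers $\gamma_{i,h}(k)$, $k\geq2$, are integral outside $p$, and $\beta_h$ is an algebraic integer.
\item If $q\neq p$, then $\beta_h$ is a Weil $q$-number of weight $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $m$ such that the exponents in $\Phi$ are distinct modulo $p^m$. For every $\zeta_0\in\mu_{p^\infty}$ we have
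\[
p^m\gamma_{i,h}(k)=\sum_{\zeta\in\zeta_0\mu_{p^m}}\zeta^{-h}c_i(k,\zeta).
\]
If the order of $\zeta_0$ is large in terms of $k$, the right side is an algebraic integer by \eqref{eq:minpoly}. Since $m$ does not depend on $k$, letting $k$ grow shows that $\beta_h$ is integral. This proves (1).

For (2), write $q=\eta_0w^e$ with $\eta_0\in\mu_{p-1}$ and $e\in p^v\Z_p$. If $P$ lies above $(k,\zeta)$, the character $\varepsilon$ of $f_P$ satisfies $\varepsilon(q)=\eta\zeta^e$, where $\eta\in E$ is a value of a character modulo $Np$. For fixed $k$, the same $\eta$ occurs for infinitely many $\zeta$. Fix any embedding $\Qb\subset\mathbb C$. The relation $\overline x=\varepsilon(q)^{-1}x$ holds for $x=a_q(f_P)$, and for its conjugates over $E_\infty$, since these are eigenvalues of forms with the same character. By \eqref{eq:minpoly},
\[
\overline{c_i(k,\zeta)}=\eta^{-i}\zeta^{-ie}c_i(k,\zeta)
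\]
for infinitely many $\zeta$. Lemma \ref{lem:indep} gives $\overline{\gamma_{i,h}(k)}=\eta^{-i}\gamma_{i,ie-h}(k)$. In particular $c_{i,ie-h}\neq0$, and comparing $k=2$ with $k=3$ gives $|\beta_h|=|\beta_{ie-h}|$. The product of these two numbers is $w^{ie}=(q/\eta_0)^i$. Hence $|\beta_h|=q^{i/2}$.
\end{proof}

\section{The eigenvalue at $p$}\label{sec:p}
We will show that if $a_p$ has bounded degree, then many $a_q$ satisfy equations with a bounded number of terms. This is incompatible with the following standard consequence of K. Ribet's results.

\begin{lemma}\label{lem:dense}
Let $f_1,\dots,f_r$ be cuspidal eigenforms without CM, of distinct weights $k_j\geq2$. Let $q$ run over the primes which are primitive roots modulo $p^2$ and do not divide the levels. Then the vectors $(a_q(f_1),\dots,a_q(f_r))$ are Zariski dense in $\mathbb A^r$ over $\Qb_p$.
\end{lemma}
\begin{proof}
Let $G^0$ be the identity component of the Zariski closure of the image of the product of the $p$-adic representations attached to the $f_j$. By \cite{Rib77}, it maps onto each factor of $\PGL_2^r$. By Goursat's lemma, its image in a pair of factors is either everything or the graph of an automorphism. In the second case two of the adjoint representations would be isomorphic on an open subgroup. This is impossible, as their Hodge--Tate weights are $0,\pm(k_j-1)$. Since $\PGL_2$ is simple, surjectivity onto all pairs gives surjectivity onto $\PGL_2^r$. Thus $G^0\supset\SL_2^r$. By Chebotarev's theorem, the Zariski closure of the Frobenius elements in question contains a coset of $\SL_2^r$. The traces map such a coset onto $\mathbb A^r$.
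\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Up}]
Apply Section \ref{sec:MM} to $a_p$. For every point $P$ of any weight, a conjugate of $P(a_p)$ is a root of some $\Phi_{k,\zeta}\in E_\infty[X]$. Hence $P(a_p)$ has degree at most $d[E:\Q]$ over $\Q_\infty$. As Hida observed, the conjugates of $f_P$ over $\Q_\infty(P(a_p))$ are again ordinary, and they define points of $\hh$ over the same point of $\Lambda$. There are at most $R$ of them. We conclude that there is an integer $D$ such that
\begin{equation}\label{eq:D}
[\Q_\infty(P(a_q)):\Q_\infty]\leq D\quad\text{for all $q\nmid N$ and all points $P$ of all weights.}
\end{equation}

Now let $q\nmid Np$ be a primitive root modulo $p^2$, and apply Section \ref{sec:MM} to $a_q$. From here on, $d$, $E$ and $\Phi$ refer to $a_q$; in particular $d\leq D$. We claim that the number of terms of $\Phi$ is bounded independently of $q$.

Let $k\in\{2,3\}$. By \eqref{eq:minpoly} and \eqref{eq:D}, for almost all $\zeta$ the coefficients of $\Phi_{k,\zeta}$ generate over $\Q_\infty$ a subfield of $E_\infty$ of degree at most $D!$. There are finitely many intermediate fields, so one of them, say $M_k$, occurs for infinitely many $\zeta$. For $\sigma\in\Gal(\Qb/M_k)$, apply Lemma \ref{lem:indep} to
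\[
\sum_h\big(\sigma\gamma_{i,h}(k)-\gamma_{i,h}(k)\big)\zeta^h .
\]
This shows that $\gamma_{i,h}(k)\in M_k$. Hence, whenever $c_{i,h}\neq0$, the number $\beta_h$ lies in $M_2M_3$, a field of degree at most $D_1:=(D!)^2$ over $\Q_\infty$.

The prime $q$ is inert in $\Q_\infty$. Therefore $M_2M_3$ has at most $D_1$ places above $q$, each of ramification index at most $D_1$. By Kronecker's theorem, a Weil $q$-number of weight $i$ is determined up to roots of unity by its valuations at these places. There are at most $(iD_1+1)^{D_1}$ choices for them. Distinct exponents $h$ give numbers $\beta_h$ which are distinct modulo roots of unity. By Lemma \ref{lem:weil}, the polynomial $\Phi$ thus has at most $B$ terms, with $B$ depending only on $D$. This proves the claim.

Next we descend from $s$ to $t$. The extension $\Frac\cO_L[[s-1]]/\Frac\Lambda$ is Galois. Its group is generated by $\Gal(L/\Q_p)$ and the substitutions $s\mapsto\xi s$, $\xi\in\mu_{p^v}$. The conjugates of $\Phi$ are monic and irreducible in $\Qb[H][X]$, so two distinct ones have nonzero resultant. By Lemma \ref{lem:indep}, this resultant is also nonzero as a power series in $s-1$. Each conjugate of $\Phi$ vanishes at a conjugate of $a_q$ over $\Frac\Lambda$. Hence $\Phi$ has at most $R$ distinct conjugates.

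Their product $\Psi$ lies in $\Lambda[1/p][X]$, is monic of degree at most $RD$, has at most $B^R$ terms, and vanishes at $a_q$. By invariance under $\mu_{p^v}$, its exponents lie in $p^v\Z_p$. We may therefore write
\[
\Psi=X^n+\sum_{j=1}^{B^R}c_jt^{h_j}X^{n_j},\qquad n_j<n\leq RD,\quad c_j\in\Q_p,\quad h_j\in\Z_p .
\]

Suppose that $\I$ has no CM. Choose $r>2B^R$ distinct weights $k_1,\dots,k_r$ and points $P_\nu$ with $P_\nu(t)=u^{k_\nu}$ such that no $f_{P_\nu}$ has CM. These choices do not depend on $q$. With $\lambda_j=u^{h_j}$, the numbers $x_\nu=P_\nu(a_q)$ satisfy
\[
x_\nu^n+\sum_{j=1}^{B^R}c_j\lambda_j^{k_\nu}x_\nu^{n_j}=0\qquad(1\leq\nu\leq r).
\]
Regard the $c_j$, $\lambda_j$ and $x_\nu$ as variables. For each of the finitely many choices of $n$ and $(n_j)$, these equations define a variety which is finite over $\mathbb A^{2B^R}$. Hence, as $q$ varies, the vectors $(x_\nu)$ stay in a closed subset of $\mathbb A^r$ of dimension at most $2B^R<r$. This contradicts Lemma \ref{lem:dense}.
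\end{proof}

\section{Eigenvalues away from $p$}\label{sec:l}
Let $\I$, $\ell$ and $g$ be as in Theorem \ref{thm:main}. We assume that $a_\ell$ has bounded degree and seek a contradiction. The notation is that of Section \ref{sec:MM}, with $q=\ell$. After replacing $g$ by a conjugate, $a_\ell(g)$ is a root of some $\Phi_{k_1,\zeta_1}$ with $k_1\geq3$. Fix an embedding $\Qb\subset\Qb_\ell$ for which $a_\ell(g)$ is a unit. In this section, units and limits are taken with respect to this embedding.

\subsection{Ordinary forms of fixed level}
Property \eqref{eq:minpoly} gives irreducibility when $k$ is fixed and $\zeta$ varies. We now need it with these roles exchanged, and use the following result of Zannier \cite[Theorem 1]{Zan10}.

\begin{theorem}\label{thm:HIT}
Let $Z\to\mathbb G_m^n$ be a finite surjective morphism over a number field $F$ whose pullback by $z\mapsto z^m$ is geometrically irreducible for every $m\geq1$. Let $x\in\mathbb G_m^n(F)$ generate a Zariski dense subgroup. Then the fibre over $x^j$ is irreducible over $F$ for all $j$ in some arithmetic progression.
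\end{theorem}

\begin{lemma}\label{lem:ordinary}
There are $\zeta\in\mu_{p^\infty}$, a level $N'=Np^r$, and integers $k_2\geq2$ and $M\geq1$ with the following property. For every large $k\equiv k_2\pmod M$ there is a normalized eigenform $g_k\in S_k(\Gamma_1(N'))$ without CM such that $a_\ell(g_k)$ is a unit and a root of $\Phi_{k,\zeta}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:weil}, the numbers $\gamma_{i,h}(k)$ and the $\beta_h$ occurring in them are $\ell$-integral. Since $\Phi_{k_1,\zeta_1}$ has a unit root, some
\[
\gamma_{i_0,h_0}(k_1)=\gamma_{i_0,h_0}(2)\,\beta_{h_0}^{k_1-2}
\]
is a unit. As $k_1\geq3$, both $\gamma_{i_0,h_0}(2)$ and $\beta_{h_0}$ are units. Thus $\gamma_{i_0,h_0}(k)$ is a unit for every $k$.

For $k\geq3$, the reduction of $\sum_h\gamma_{i_0,h}(k)[h]$ in $\overline{\mathbb F}_\ell[H]$ is therefore nonzero, and it is periodic in $k$. The product of these finitely many reductions is nonzero, because $\overline{\mathbb F}_\ell[H]$ is a domain. Since $\ell\neq p$, Fourier inversion on $\mu_{p^m}$ for large $m$ shows that the product does not vanish at some $\zeta\in\mu_{p^m}$. For this $\zeta$, the coefficient $c_{i_0}(k,\zeta)$ is a unit for all $k\geq3$. Hence $\Phi_{k,\zeta}$ has a unit root for all $k\geq3$.

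The point $b\in\T(E)$ generates a Zariski dense subgroup, since $\beta_h\neq1$ for $h\neq0$. By Lemma \ref{lem:PB}, Theorem \ref{thm:HIT} applies to the cover $\Phi(X,zz_\zeta)=0$ over $E(\zeta)$. (If $H=0$, then $d=1$ and this step is not needed.) Thus $\Gal(\Qb/E(\zeta))$ permutes the roots of $\Phi_{k,\zeta}$ transitively for all $k$ in a progression $k_2+M\Z$.

For large $k$ in this progression, choose $P$ above $(k,\zeta)$. The form $f_P$ has no CM, and it lies in $S_k(\Gamma_1(Np^r))$ with $r$ depending only on $\zeta$. Take for $g_k$ a conjugate of $f_P$ whose eigenvalue at $\ell$ is a unit root of $\Phi_{k,\zeta}$.
\end{proof}

\subsection{The $\ell$-adic family}
Let $\Lambda'=\Z_\ell[[t'-1]]$ and $u'=1+\ell$. We use the variable $\kappa=k-k_2$, and embed $\Lambda'$ in $\Qb_\ell[[\kappa]]$ by
\[
t'\longmapsto (u')^{k_2}\exp(\kappa\log u').
\]
Let $\mathcal K$ be the field of Puiseux series in $\kappa$ over $\Qb_\ell$, and let $\mathcal A$ be the algebraic closure of $\Frac\Lambda'$ in $\mathcal K$. Both fields are stable under $d/d\kappa$, which acts on $\Lambda'$ as $(\log u')\,t'\,d/dt'$.

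\begin{lemma}\label{lem:exp}
If $\lambda_1,\dots,\lambda_n\in\Qb_\ell$ are distinct modulo $\Q_\ell$, then the series $\exp(\lambda_j\kappa)$ are linearly independent over $\mathcal A$.
\end{lemma}
\begin{proof}
Take a relation $\sum A_j\exp(\lambda_j\kappa)=0$ of minimal length. After dividing by the first term, we may assume that $A_1=1$ and $\lambda_1=0$. Differentiation gives a shorter relation, so $dA_2/d\kappa=-\lambda_2A_2$, where $A_2\neq0$ and $\lambda_2\notin\Q_\ell$.

Let $\cO$ be the ring of integers of $\Q_\ell(\lambda_2)$, and let $A$ be the norm of $A_2$ to $\Frac\cO[[t'-1]]$. Then $t'\,dA/dt'=eA$ with $e\notin\Q_\ell$. In particular $A$ has no zeros or poles in the open unit disc. By Weierstrass preparation, it is a constant multiple of a unit of $\cO[[t'-1]]$. The differential equation identifies this unit, suitably normalized, with $\sum_j\binom ej(t'-1)^j$. This series therefore defines an endomorphism of the formal multiplicative group over $\cO$. Its endomorphism ring is $\Z_\ell$, so $e\in\Z_\ell$, a contradiction.
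\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g_k$ be as in Lemma \ref{lem:ordinary}. Its ordinary $\ell$-stabilization has a $U_\ell$-eigenvalue $\alpha_k\equiv a_\ell(g_k)\pmod{\ell^{k-1}}$. It is a member, at $t'=(u')^k$, of an $\ell$-adic Hida family of tame level $N'$, and that family has no CM. Let $Q(X,t')\in\Lambda'[X]$ be the product of the minimal polynomials of $U_\ell$ on the finitely many families of tame level $N'$ without CM. Then $Q(\alpha_k,(u')^k)=0$.

Keep only those terms of $\Phi$ for which $\beta_h$ is a unit, and set
\[
\Phi^0(X,\kappa)=X^d+\sum_{i=1}^d\ \sum_{h:\ \beta_h\text{ a unit}}\gamma_{i,h}(k_2)\,\zeta^h\exp(\kappa\log\beta_h)\,X^{d-i}.
\]
Replace $M$ by a multiple such that $\beta_h^M\equiv1\pmod{\ell^2}$ for these $h$. The exponentials then converge on the disc $|\kappa|_\ell\leq|M|_\ell$, and they take the values $\beta_h^\kappa$ for $\kappa\in M\Z$. The omitted terms of $\Phi_{k,\zeta}$ tend to zero as the integer $k$ tends to infinity. Hence $\Phi^0(\alpha_k,k-k_2)\to0$ along the progression.

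Both $Q$ and $\Phi^0$ specialize to monic polynomials with integral coefficients. The convergent series
\[
\rho(\kappa)=\Res_X\big(Q(X,t'),\Phi^0(X,\kappa)\big)
\]
therefore tends to zero as the integer $\kappa\in M\Z$ tends to $+\infty$. For every $\kappa\in M\Z$, continuity gives $\rho(\kappa)=\lim_n\rho(\kappa+M\ell^n)=0$. Thus $\rho$ vanishes identically, and $Q$ and $\Phi^0$ have a common root $\alpha\in\mathcal A$. By the definition of $Q$, there are a family $\I'$ without CM and a $\Lambda'$-embedding $\I'\subset\mathcal A$ sending $U_\ell$ to $\alpha$.

Put $\tau=t'/(u')^{k_2}$. For $\lambda\in\Q_\ell$, some power of $\exp(\lambda\kappa)$ has the form $\tau^e$ with $e\in\Z_\ell$. So $\exp(\lambda\kappa)$ lies in $\mathcal A$ and is integral over the ring
\[
S=\Q[\tau^e:e\in\Z_\ell]\subset\Lambda'[1/\ell].
\]
Group the terms of the equation $\Phi^0(\alpha,\kappa)=0$ according to the class of $\log\beta_h$ modulo $\Q_\ell$, placing $\alpha^d$ in the class of $0$. By Lemma \ref{lem:exp}, each group has sum zero. The class of $0$ gives a monic equation for $\alpha$. Its coefficients are integral over $S$, because the numbers $\gamma_{i,h}(k_2)\zeta^h$ are algebraic.

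Consequently $U_\ell\in\I'$ satisfies a monic equation over $S$. Every point of $\I'$ of weight $k_2$ maps $S$ into $\Q(\mu_{\ell^\infty})$. So the eigenvalues of $U_\ell$ at these points have bounded degree over that field. Theorem \ref{thm:Up}, applied at the prime $\ell$, shows that $\I'$ has CM. This contradiction proves the first assertion.

The density statement follows from a well-known argument. Choose a member $g$ of weight $3$ without CM, with character $\varepsilon$ and Hecke field $F$. Let $\ell\nmid Np$ be unramified in $F$, and suppose that $a_\ell(g)$ is divisible by every prime above $\ell$. Then $a_\ell(g)/\ell$ is an integer of $F$ of house at most $2$. Hence $a_\ell(g)^2/(\varepsilon(\ell)\ell^2)$ lies in a fixed finite set. This number is the value of $\operatorname{tr}^2/\det$ at a Frobenius element in the $p$-adic representation of $g$. The Zariski closure of the image contains $\SL_2$, so this function is nonconstant on each of its components. By Chebotarev's theorem for $p$-adic Lie groups \cite{Ser81}, such primes $\ell$ have density zero.
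\end{proof}

It remains to deduce the functional statement.

\begin{proof}[Proof of Corollary \ref{cor:trans}]
Suppose that $\sum_jc_j(t/u^2)^{h_j}a_\ell^{n_j}=0$, with $c_j\in\Q_p^\times$ and distinct pairs $(h_j,n_j)$. At a point $P$ with $P(t)=u^2\zeta$, this becomes $\sum_jc_j\zeta^{h_j}P(a_\ell)^{n_j}=0$. Apply a $\Qb$-linear map $\Qb_p\to\Qb$ which does not kill $c_1$. We obtain the same relations with fixed algebraic coefficients, not all zero. By Lemma \ref{lem:indep}, the resulting polynomial equation for $P(a_\ell)$ is nontrivial for all but finitely many $\zeta$. So $a_\ell$ has bounded degree, contrary to Theorem \ref{thm:main}.
\end{proof}

\section{Some Remarks}
\begin{remark}\label{rem:weil}
The approach of \cite{Hid11,Hid14}, sketched in \cite[Section 6.1]{Stu21}, works with the eigenvalues of Frobenius at $\ell$. As we read it, it uses that the extensions of $\Q_\infty$ of bounded degree which are tamely ramified at $\ell$ contain, all together, only finitely many Weil $\ell$-numbers of a given weight up to roots of unity. This holds in each single extension, but not in their union.

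Indeed, for $\zeta\in\mu_{p^\infty}$ let $\pi_\zeta$ be a root of
\[
X^2-(\zeta+\zeta^{-1})X+\ell .
\]
It is a Weil $\ell$-number of weight one and has degree at most two over $\Q_\infty$. The extension is unramified at $\ell$, since $\zeta+\zeta^{-1}$ is a unit. Suppose that infinitely many $\pi_\zeta$ had the form $\xi\pi$, with $\pi$ fixed and $\xi$ a root of unity. As the order of $\xi$ grows, its conjugates over $\Q(\pi)$ become dense in the unit circle. Some conjugate of $\pi_\zeta$ would then have real part close to $\sqrt\ell$, whereas all these real parts are at most $1$. For this reason Section \ref{sec:MM} has to allow arbitrary algebraic functions on a torus, and not only characters.
\end{remark}

The ordinary member $g$ was used only in Lemma \ref{lem:ordinary}, to find a term of $\Phi$ which is a unit in all weights. Without such a term, the valuations of $a_\ell$ might be positive, or even grow linearly with the weight, and the forms would not lie on an $\ell$-adic Hida family. Our argument leaves the following open.

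\begin{question}\label{question}
Does the conclusion of Theorem \ref{thm:main} hold for every prime $\ell\nmid Np$? For $\ell\geq5$ it would suffice to show that every family without CM has a member of weight at least $3$ which is ordinary at some prime above $\ell$.
\end{question}

\end{document}
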